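\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}

\numberwithin{equation}{section}

\begin{document}

\title[A Perron--Frobenius theorem for polynomial algebras]{A Perron--Frobenius theorem for automorphisms and endomorphisms of polynomial algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $A$ be a finitely generated subalgebra of a polynomial algebra over an arbitrary field. We prove that the dynamical degree of every endomorphism of $A$ is an algebraic integer of degree at most $\dim A$, and that none of its conjugates has a larger absolute value. For automorphisms of the polynomial algebra in $n\geq 2$ variables the degree of this integer is at most $n-1$. Both bounds are sharp. This proves a conjecture of N.-B.~Dang and C.~Favre in all dimensions and all characteristics.
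\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an associative algebra with $1$ over a field $\F$, generated by elements $a_1,\ldots,a_q$. The \emph{length} $\ell(b)$ of an element $b\in A$ is the least integer $e\geq 0$ such that $b$ is a linear combination of products of at most $e$ generators. For an endomorphism $\varphi$ of the $\F$-algebra $A$ put
$$\deg\varphi=\max\{1,\ell(\varphi(a_1)),\ldots,\ell(\varphi(a_q))\},\qquad
\lambda(\varphi)=\lim_{m\to\infty}(\deg\varphi^m)^{1/m}.$$
The sequence $\deg\varphi^m$ is submultiplicative. Hence the limit exists and $\deg\varphi^m\geq\lambda(\varphi)^m$. The number $\lambda(\varphi)$ does not depend on the generators. It is called the (first) \emph{dynamical degree} of $\varphi$. If $A=\F[x_1,\ldots,x_n]$, then it is the growth rate of the ordinary degrees of the iterates of a polynomial map.

Much of the work on the groups $\Aut(A)$ and on Cremona groups is guided by the analogy with matrices. O.~Bezushchak, A.~Petravchuk and E.~Zelmanov \cite{BPZ} found analogs of the theorems of Selberg, Burnside--Schur and Engel for automorphisms and derivations of affine commutative and PI-algebras. These theorems deal with elements of finite order and with nilpotent elements. For an arbitrary element, the dynamical degree plays the role of the spectral radius. However, there is no characteristic polynomial, and one has to ask:
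\begin{center}
\emph{is the dynamical degree an eigenvalue of an integer matrix?}
\end{center}

M.~Bellon and C.-M.~Viallet \cite{BV} conjectured that dynamical degrees of rational maps are algebraic integers. J.~Bell, J.~Diller and M.~Jonsson \cite{BDJ} disproved this. Together with H.~Krieger \cite{BDJK}, they found transcendental dynamical degrees in the Cremona group of rank $3$.

Polynomial maps were expected to behave better. S.~Friedland and J.~Milnor \cite{FM} showed that the dynamical degree of an automorphism of the plane is an integer. C.~Favre and M.~Jonsson \cite{FJ} proved that for an endomorphism of the plane it is an algebraic integer of degree at most $2$; M.~Abboud \cite{Abboud} extended this to affine surfaces. In characteristic zero, N.-B.~Dang and C.~Favre \cite{DF} obtained algebraicity, without integrality, under a spectral gap assumption. They deduced that for automorphisms of the three-dimensional space $\lambda(\varphi)$ is an algebraic number of degree at most $6$. For recent bounds on the ratio $\deg\varphi^m/\lambda(\varphi)^m$ see F.~Hu \cite{Hu}.

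A real algebraic integer $\lambda\geq 1$ is called a \emph{weak Perron number} if $|\lambda'|\leq\lambda$ for all its conjugates $\lambda'$. By the theorems of O.~Perron, G.~Frobenius and D.~Lind \cite{Lind}, these numbers are exactly the nonzero spectral radii of matrices with nonnegative integer entries.

N.-B.~Dang and C.~Favre conjectured that the dynamical degree of an endomorphism (respectively, automorphism) of $\F[x_1,\ldots,x_n]$ is an algebraic integer of degree at most $n$ (respectively, $n-1$). See \cite{DF} and the paper of J.~Blanc and I.~van Santen \cite{BvS}, where the question is stated in a stronger form, for weak Perron numbers. To our knowledge, it was open for every $n\geq 3$.

We prove the stronger form, and we do it for a wider class of algebras.

\begin{theorem}\label{Th1} Let $\F$ be a field and let $n\geq 1$.
\begin{enumerate}
\item[(a)] Let $A$ be a finitely generated subalgebra of a polynomial algebra over $\F$, of Krull dimension $n$. Then for every endomorphism $\varphi$ of $A$ the number $\lambda(\varphi)$ is a weak Perron number of degree at most $n$.
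\item[(b)] Every weak Perron number of degree at most $n$ arises in this way.
\end{enumerate}
\end{theorem}

Besides polynomial algebras, theorem \ref{Th1} covers all their finitely generated subalgebras of invariants.

\begin{theorem}\label{Th2}
Let $\varphi$ be an automorphism of $\F[x_1,\ldots,x_n]$, $n\geq 2$. Then $\lambda(\varphi)$ is a weak Perron number of degree at most $n-1$.
\end{theorem}

In particular, for $n=3$ the dynamical degree is an integer or a quadratic integer. It was shown in \cite{BvS} that every weak Perron number is the dynamical degree of a polynomial automorphism in some number of variables. Hence we get a complete description.

\begin{corollary}\label{Cor1}
The dynamical degrees of automorphisms of the algebras $\F[x_1,\ldots,x_n]$, $n\geq 1$, are exactly the weak Perron numbers.
\end{corollary}

\begin{corollary}\label{Cor2}
Fix $n$ and let $\F$, $A$, $\varphi$ vary as in theorem $\ref{Th1}(a)$. Then every bounded interval contains only finitely many of the numbers $\lambda(\varphi)$. If $\lambda(\varphi)>1$, then $\lambda(\varphi)\geq 2^{1/(4n)}$.
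\end{corollary}

Indeed, a bound for $\lambda(\varphi)$ bounds the coefficients of its minimal polynomial. The second assertion follows from the theorem of V.~Dimitrov \cite{Dimitrov}: a nonzero algebraic integer of degree $r$ that is not a root of unity has a conjugate of absolute value at least $2^{1/(4r)}$. For comparison, the endomorphism $x_1\mapsto x_2\mapsto\cdots\mapsto x_n\mapsto x_1^2$ has dynamical degree $2^{1/n}$.

\begin{corollary}\label{Cor3}
Let $\varphi$ be an endomorphism of $\Z[x_1,\ldots,x_n]$ with a nonzero Jacobian, and let $\varphi_p$ be its reduction modulo $p$. Then $\lambda(\varphi_p)=\lambda(\varphi)$ for all but finitely many primes $p$.
\end{corollary}

Clearly, $\lambda(\varphi_p)\leq\lambda(\varphi)$. J.~Xie \cite{Xie} proved that dynamical degrees are lower semicontinuous in families of dominant maps, so $\lambda(\varphi_p)\to\lambda(\varphi)$ as $p\to\infty$. It remains to apply corollary \ref{Cor2}.

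Theorems \ref{Th1}(a) and \ref{Th2} follow from the existence of a substitute for the Perron eigenvector. A \emph{degree function} on a commutative domain $A$ over $\F$ is a map $\delta:A\setminus\{0\}\to\R$, extended by $\delta(0)=-\infty$, such that
$$\delta(bc)=\delta(b)+\delta(c),\qquad \delta(b+c)\leq\max\{\delta(b),\delta(c)\},\qquad \delta(\F^*)=0.$$
Thus $-\delta$ is a valuation. Negative degrees are allowed.

\begin{theorem}\label{Th3}
In the setting of theorem $\ref{Th1}(a)$, suppose that $\varphi$ is injective and $\lambda=\lambda(\varphi)>1$. Then there is a degree function $\delta$ on $A$ such that
\begin{enumerate}
\item[(a)] $\delta(\varphi(b))\leq\lambda\,\delta(b)$ for all $b\in A$;
\item[(b)] for some generator $a\in\{a_1,\ldots,a_q\}$ we have $\delta(\varphi^m(a))=\lambda^m$ for all $m\geq 0$;
\item[(c)] there are real numbers $w_1,\ldots,w_r$, $r\leq n$, and $C$ such that for every nonzero $b\in A$
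$$\delta(b)=k_1w_1+\cdots+k_rw_r,\quad\text{where}\quad k_i\in\Z,\quad |k_i|\leq C\ell(b).$$
\end{enumerate}
\end{theorem}

The idea of reading off $\lambda(\varphi)$ from a valuation comes from \cite{FJ,DF}. Properties (a) and (b) were used in \cite{BvS} for weighted degrees in the variables $x_i$. We replace the valuation tree of \cite{FJ} and the spectral gap of \cite{DF} with a fixed point argument on one finite polyhedron. The fixed point satisfies (b) for $m\leq n$, and a chain of prime ideals in the associated graded algebra then gives (b) for all $m$.

The result also extends to the basic noncommutative PI-algebras.

\begin{theorem}\label{Th4}
Let $R$ be the $\F$-algebra generated by $q\geq 2$ generic $s\times s$ matrices. Then the dynamical degree of every endomorphism of $R$ is a weak Perron number of degree at most $(q-1)s^2+1$.
\end{theorem}

\section{Preliminaries}

We begin with some reductions and with the known results on which the proofs rely.

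\subsection{}\label{primes}
Let $B$ be a commutative domain of transcendence degree at most $n$ over $\F$, not necessarily finitely generated, and let $\psi$ be an endomorphism of $B$. The ideals
$$(0)\subseteq\ker\psi\subseteq\ker\psi^2\subseteq\cdots$$
are prime. If two consecutive terms coincide, then the chain is constant from that point on. Factoring out a nonzero prime ideal lowers the transcendence degree. Therefore,
\begin{equation}\label{kernels}
\ker\psi^m=\ker\psi^n\quad\text{for all }m\geq n.
\end{equation}

\subsection{}\label{reductions}
Let $A\subseteq\F[y_1,\ldots,y_N]$ and $\varphi$ be as in theorem \ref{Th1}(a). Extension of scalars does not change lengths, so we may assume that $\F$ is algebraically closed.

We may also assume that $\varphi$ is injective. Indeed, the subalgebra $B=\varphi^n(A)$ is invariant, $\dim B\leq n$, and $\varphi$ is injective on $B$ by \eqref{kernels}. Let $\ell_B$ be the length in the generators $\varphi^n(a_i)$. Then
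$$\ell_B(\varphi^n(b))\leq\ell(b),\qquad \ell(c)\leq\ell_B(c)\deg\varphi^n\qquad (b\in A,\ c\in B).$$
Hence $\lambda(\varphi|_B)=\lambda(\varphi)$.

Finally, we may assume that $N=n=\dim A$. Choose a point of $\mathbb A^N$ at which the fiber of the dominant morphism $\mathbb A^N\to\Spec A$ has dimension $N-n$. This point is isolated in the intersection of the fiber with a general $n$-dimensional affine subspace through it. Such a subspace dominates $\Spec A$.

\subsection{}\label{degrees}
Let $K$ be the field of fractions of $A$. Degree functions and injective endomorphisms of $A$ extend uniquely to $K$. For a degree function $\delta$ on $K$, or on an extension of $K$, put
$$\|\delta\|=\max\{0,\delta(a_1),\ldots,\delta(a_q)\}.$$
Then
\begin{equation}\label{upper}
\delta(b)\leq\|\delta\|\,\ell(b),\qquad b\in A.
\end{equation}
We write $\delta\leq\delta'$ if $\delta(b)\leq\delta'(b)$ for all $b\in A$. Note that only elements of $A$ are tested here.

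For a finite extension $L$ of $K$, let $V(L)$ be the set of degree functions $\delta$ on $L$ with $\|\delta\|=1$, with the topology of pointwise convergence on $L^*$. The restriction map $\pi:V(L)\to V(K)$ is continuous and surjective.

It is also closed. Indeed, suppose that $(\delta_i)$ is a net in $V(L)$ and $\pi(\delta_i)$ converges. For $h\in L^*$, the minimal polynomials of $h$ and $h^{-1}$ over $K$ show that the numbers $\delta_i(h)$ are eventually bounded. Hence a universal subnet of $(\delta_i)$ converges in $V(L)$. In particular, $\pi$ is a quotient map.

Suppose that a finite group $\Gamma$ acts on $L$ over $K$ and the extension $L^\Gamma/K$ is purely inseparable. Then, by the conjugacy theorem for valuations, the fibers of $\pi$ are the $\Gamma$-orbits.

\subsection{}\label{alteration}
We will use the following theorem of A.~J.~de Jong \cite[Theorem 7.3]{deJong}. Let $X_1$ be a projective variety over an algebraically closed field $\F$, let $\Gamma_1$ be a finite group of automorphisms of $X_1$, and let $Z$ be a proper closed invariant subset. Then there exist a smooth projective variety $Y$, a finite group $\Gamma$ of automorphisms of $Y$, an epimorphism $\Gamma\to\Gamma_1$ and an equivariant surjective generically finite morphism $Y\to X_1$ such that
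\begin{enumerate}
\item[(1)] the extension $\F(Y)^\Gamma/\F(X_1)^{\Gamma_1}$ is purely inseparable;
\item[(2)] the preimage of $Z$ is contained in a divisor with simple normal crossings.
\end{enumerate}
In characteristic zero an equivariant resolution of singularities suffices.

\subsection{}\label{monomial}
Let $D$ be a divisor with simple normal crossings on a smooth projective variety $Y$. Let $\xi$ be the generic point of a component of the intersection of $r\geq 1$ components of $D$, with local equations $z_1,\ldots,z_r$. An element $h\in\mathcal O_{Y,\xi}$ has an expansion $h=\sum c_\alpha z^\alpha$ with coefficients in a coefficient field of the completed local ring. For $w\in\R^r_{\geq 0}$ the formula
\begin{equation}\label{mon}
\delta_{\xi,w}(h)=-\min\{\langle w,\alpha\rangle\mid c_\alpha\neq 0\}
\end{equation}
defines a degree function on $\F(Y)$. It does not depend on the choices made, and it depends continuously on $w$. These cones of degree functions are glued along their faces and form the cone over the dual complex of $D$.

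Let $\delta$ be a degree function on $\F(Y)$ whose center $x$ (that is, the center of the valuation $-\delta$) lies on $D$. Let $z_1,\ldots,z_r$ be local equations at $x$ of all components of $D$ through $x$. Let $\xi$ be the generic point of the component of their intersection that contains $x$. Put
$$\rho_Y(\delta)=\delta_{\xi,w},\quad\text{where}\quad w_i=-\delta(z_i).$$
The map $\rho_Y$ is continuous and fixes all $\delta_{\xi,w}$ with $w\neq 0$. Moreover,
\begin{equation}\label{up}
\delta(h)\leq\rho_Y(\delta)(h)\leq 0,\qquad h\in\mathcal O_{Y,x}.
\end{equation}
The first inequality is an equality if $h$ is a unit times a monomial in $z_1,\ldots,z_r$. For these facts see \cite{Thuillier} and \cite[Sections 3, 4]{JM}.

\subsection{}\label{topology}
Let a finite group $\Gamma$ act simplicially on a finite simplicial complex $P$. After two barycentric subdivisions, $P/\Gamma$ is a simplicial complex and the projection maps each simplex isomorphically onto a simplex. The map $H_*(P,\Q)\to H_*(P/\Gamma,\Q)$ is surjective; see \cite[Chapter III]{Bredon}.

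By the Lefschetz theorem, if a finite simplicial complex has the rational homology of a point, then each of its continuous self-maps has a fixed point.

\section{Polyhedra of degree functions}

Until the end of the proof of theorem \ref{Th3}, the field $\F$ is algebraically closed, $A\subseteq\F[y_1,\ldots,y_n]$ has dimension $n$, the endomorphism $\varphi$ is injective and $\lambda=\lambda(\varphi)>1$. We assume that the generators $a_i$ are nonzero, and put
$$S=\{\varphi^j(a_i)\mid 1\leq i\leq q,\ 0\leq j\leq n-1\}.$$

The point $(1:a_1:\cdots:a_q)$ and the elements of $S$ embed $\Spec A$ in $\PP^q\times(\PP^1)^S$. Let $X$ be the closure of the image. The complement of $\Spec A$ in $X$ is the preimage of the hyperplane at infinity of $\PP^q$.

Choose a finite normal extension $K_1$ of $K$ that contains $y_1,\ldots,y_n$. Apply \textbf{\ref{alteration}} to the normalization of $X$ in $K_1$, the group $\Aut(K_1/K)$ and the preimage of $X\setminus\Spec A$. We get a smooth projective variety $Y$ over $X$ and a finite group $\Gamma$ acting on $Y$ over $X$. The field $L=\F(Y)$ contains $y_1,\ldots,y_n$, and $L^\Gamma/K$ is purely inseparable. This use of alterations follows V.~Berkovich \cite{Berk2}.

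Let $H$ be the pullback to $Y$ of the hyperplane at infinity. Its support $D$ is $\Gamma$-invariant and has simple normal crossings. Let $t$ be a local equation of $H$ at a point $x\in Y$. Then
\begin{equation}\label{local}
t^{\ell(b)}b\in\mathcal O_{Y,x}\quad\text{for all } b\in A,
\end{equation}
and $\|\delta\|=-\delta(t)$ for every degree function $\delta$ on $L$ with center $x$. In particular, all elements of $V(L)$ have centers on $D$.

The functions $\delta_{\xi,w}$ of norm $1$ form a copy $\widetilde\Delta\subseteq V(L)$ of the dual complex of $D$. Put
$$\Delta=\pi(\widetilde\Delta)\subseteq V(K).$$
By \textbf{\ref{degrees}}, the compact space $\Delta$ is homeomorphic to $\widetilde\Delta/\Gamma$. After several barycentric subdivisions of $\widetilde\Delta$ both spaces become simplicial complexes as in \textbf{\ref{topology}}. Every subdivision of $\Delta$ lifts to an invariant subdivision of $\widetilde\Delta$.

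\begin{lemma}\label{L1}
For every nonzero $b\in A$ the function $\delta\mapsto\delta(b)$ is convex on each simplex of $\Delta$. There is a continuous retraction $\rho:V(K)\to\Delta$ such that for all $\delta\in V(K)$
\begin{enumerate}
\item[(1)] $\rho(\delta)\geq\delta$;
\item[(2)] if $b\in S$ and $\rho(\delta)(b)>0$, then $\rho(\delta)(b)=\delta(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\delta_{\xi,w}$ has norm $1$, then
\begin{equation}\label{formula}
\delta_{\xi,w}(b)=\ell(b)+\delta_{\xi,w}(t^{\ell(b)}b).
\end{equation}
By \eqref{mon} and \eqref{local}, this is a maximum of affine functions of $w$. Hence it is convex.

Let $\delta\in V(L)$ have center $x$. The local equation $t$ at $x$ is a unit times a monomial, so $\rho_Y(\delta)(t)=\delta(t)$. Thus $\rho_Y$ retracts $V(L)$ onto $\widetilde\Delta$. Applying \eqref{up} to $t^{\ell(b)}b$ we get $\rho_Y(\delta)\geq\delta$.

An element $b\in S$ defines a morphism $Y\to\PP^1$ whose poles lie on $D$. If $b$ is regular at $x$, then $\rho_Y(\delta)(b)\leq 0$. Otherwise $b^{-1}$ is regular at $x$ and vanishes only on $D$. Then $b^{-1}$ is a unit times a monomial, and $\rho_Y(\delta)(b)=\delta(b)$.

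The map $\rho_Y$ commutes with $\Gamma$. By \textbf{\ref{degrees}}, it induces a continuous map $\rho:V(K)\to\Delta$, which has the required properties.
\end{proof}

\begin{lemma}\label{L2}
Every $\delta\in\Delta$ has property $(c)$ of theorem $\ref{Th3}$.
\end{lemma}

\begin{proof}
Passing to a face, we can write $\delta=\pi(\delta_{\xi,w})$, where $w_1,\ldots,w_r$ are all positive and $r\leq n$. Let $0\neq b\in A$, $e=\ell(b)$ and $h=t^eb$. Then $h$ is a local equation at $\xi$ of an effective divisor linearly equivalent to $eH$.

Fix a projective embedding of $Y$. The degree of this divisor is $C_1e$, where $C_1$ is the degree of $H$. Its multiplicity at $\xi$ does not exceed its degree. Hence the expansion of $h$ contains a monomial $z^\beta$ with $|\beta|\leq C_1e$. If $z^\alpha$ gives the minimum in \eqref{mon}, then $\langle w,\alpha\rangle\leq\langle w,\beta\rangle$, and so
$$|\alpha|\leq C_1e\,\frac{\max_i w_i}{\min_i w_i}.$$
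Write $t$ as a unit times $z^\gamma$. Then $\delta(b)=\langle w,e\gamma-\alpha\rangle$, which is the required representation.
\end{proof}

\begin{lemma}\label{L3}
There are $\delta_1,\ldots,\delta_k\in\Delta$ and a constant $C$ such that
$$\ell(b)\leq C+\max\{0,\delta_1(b),\ldots,\delta_k(b)\}\quad\text{for all } b\in A.$$
\end{lemma}

\begin{proof}
Let $H=\sum_{j=1}^k m_jE_j$, and let $\delta_j$ be the restriction to $K$ of $-m_j^{-1}\operatorname{ord}_{E_j}$. Elements of $A$ are regular outside $D$. Hence, for an integer $e\geq 0$,
$$M_e:=\{b\in A\mid \delta_j(b)\leq e\ \text{for all } j\}=A\cap H^0(Y,\mathcal O_Y(eH)).$$
Put $A_e=\{b\in A\mid\ell(b)\leq e\}$. Then $\bigoplus_{e\geq 0}A_e$ is the homogeneous coordinate ring of the closure of $\Spec A$ in $\PP^q$. The direct image of $\mathcal O_Y$ on this closure is coherent, so $\bigoplus_{e\geq 0}H^0(Y,\mathcal O_Y(eH))$ is a finitely generated module over this ring. Its submodule $\bigoplus_{e\geq 0}M_e$ is also finitely generated. If $C_0$ bounds the lengths of its homogeneous generators, then $M_e\subseteq A_{e+C_0}$. We can take $C=C_0+1$.
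\end{proof}

We call a subset $U\subseteq\Delta$ an \emph{upper set} if it contains every $\delta'\in\Delta$ such that $\delta'\geq\varepsilon\delta$ for some $\delta\in U$ and $\varepsilon>0$. The next lemma is the only place where the embedding of $A$ in a polynomial algebra is needed. The homotopy in its proof is V.~Berkovich's contraction of a polydisc \cite{Berk1}.

\begin{lemma}\label{L4}
Let $U\subseteq\Delta$ be an upper set. Let $Q\subseteq U$ be a nonempty subcomplex of a subdivision of $\Delta$, and suppose that there is a retraction $p:U\to Q$. Then $Q$ has the rational homology of a point.
\end{lemma}

\begin{proof}
Let $\widetilde Q$ be the preimage of $Q$ in $\widetilde\Delta$. By \textbf{\ref{topology}}, it suffices to show that $\pi:\widetilde Q\to Q$ is homotopic to a constant map.

Take new variables $u=(u_1,\ldots,u_n)$. For $b\in A\subseteq\F[y]$ write
$$b(y+u)=\sum_\alpha b_\alpha(y)u^\alpha,\qquad b_0=b.$$
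For $\delta\in\widetilde Q$ and $s\in\R$ put
$$\delta^{[s]}(b)=\max_\alpha\big(\delta(b_\alpha)+s|\alpha|\big).$$
This is the Gauss extension of $\delta$ to $L[u]$, composed with the embedding $b\mapsto b(y+u)$. Hence it is a degree function on $A$. Put also $\delta^{[-\infty]}=\pi(\delta)$. For a fixed $b\neq 0$ the value $\delta^{[s]}(b)$ is continuous on $\widetilde Q\times[-\infty,\infty)$. The term with $\alpha=0$ shows that $\delta^{[s]}\geq\pi(\delta)$. In particular, $\|\delta^{[s]}\|\geq 1$.

Since $\widetilde Q$ is compact, there is $s_0>0$ such that $\delta(y_i)\leq s_0$ for all $\delta\in\widetilde Q$ and all $i$. Let $b$ have total degree $e$ in $y$. Then $\delta(b_\alpha)\leq s_0(e-|\alpha|)$, and $b_\alpha$ is a nonzero constant for some $\alpha$ with $|\alpha|=e$. Therefore $\delta^{[s_0]}(b)=s_0e$, and $\delta^{[s_0]}$ does not depend on $\delta$.

By lemma \ref{L1}(1), the point $\rho(\delta^{[s]}/\|\delta^{[s]}\|)$ lies in the upper set $U$. Hence
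$$(\delta,s)\mapsto p\big(\rho(\delta^{[s]}/\|\delta^{[s]}\|)\big),\qquad -\infty\leq s\leq s_0,$$
is a homotopy between $\pi:\widetilde Q\to Q$ and a constant map.
\end{proof}

\section{Endomorphisms}

The endomorphism $\varphi$ acts on degree functions by $\delta\mapsto\delta\circ\varphi$. We first construct an analog of the dual Perron eigenvector. The construction is the resolvent argument known from the theory of positive operators \cite{KR}.

\begin{lemma}\label{L5}
There is a real function $G$ on the set of all degree functions on $K$ such that
\begin{enumerate}
\item[(1)] $0\leq G(\delta)\leq\|\delta\|$, and $G(c\delta)=cG(\delta)$ for $c>0$;
\item[(2)] if $\delta\leq\delta'$, then $G(\delta)\leq G(\delta')$;
\item[(3)] $G$ is convex on each simplex of $\Delta$;
\item[(4)] $G(\delta\circ\varphi)=\lambda G(\delta)$;
\item[(5)] $G$ is not identically zero on $\Delta$.
\end{enumerate}
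\end{lemma}

\begin{proof}
For $\nu>\lambda$ put
$$Z(\nu)=\sum_{m\geq 0}\nu^{-m}\deg\varphi^m,\qquad
G_\nu(\delta)=\frac{1}{Z(\nu)}\sum_{m\geq 0}\nu^{-m}\|\delta\circ\varphi^m\|.$$
By \eqref{upper}, we have $\|\delta\circ\varphi^m\|\leq\|\delta\|\deg\varphi^m$. Hence the series converge and $G_\nu$ satisfies (1). It satisfies (2) by definition and (3) by lemma \ref{L1}. Also,
\begin{equation}\label{shift}
G_\nu(\delta\circ\varphi)=\nu\big(G_\nu(\delta)-\|\delta\|/Z(\nu)\big).
\end{equation}
Since $\deg\varphi^m\geq\lambda^m$, we have $Z(\nu)\to\infty$ as $\nu$ decreases to $\lambda$.

Let $G$ be the pointwise limit of the functions $G_{\lambda+1/i}$, $i\geq 1$, along a nonprincipal ultrafilter. Properties (1)--(3) pass to the limit, and \eqref{shift} gives (4). By lemma \ref{L3},
$$\deg\varphi^m\leq C+\sum_{j=1}^k\|\delta_j\circ\varphi^m\|.$$
Since $\lambda>1$, the sum $\sum_m C\nu^{-m}$ stays bounded as $\nu\to\lambda$. Hence $\sum_jG(\delta_j)\geq 1$, which proves (5).
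\end{proof}

The set where $G$ is positive need not be compact. Convexity allows us to push it onto a finite complex without decreasing $G$.

\begin{lemma}\label{L6}
Let $P$ be a finite simplicial complex and let $G:P\to[0,\infty)$ be convex on each closed simplex. Put $U=\{x\in P\mid G(x)>0\}$. Then there exist a subcomplex $Q\subseteq U$ and a retraction $p:U\to Q$ such that, for every $x\in U$, we have $G(p(x))\geq G(x)$ and $p(x)$ lies in the smallest closed simplex containing $x$.
\end{lemma}

\begin{proof}
We use induction on the number of simplices. If $U=P$, then take $Q=P$. Otherwise choose a point $z$ with $G(z)=0$. Let $\tau$ be the smallest closed simplex containing $z$, and let $P_1$ be the subcomplex of all simplices that do not contain $\tau$.

Denote the barycentric coordinates of a point $x$ by $x_v$. For $x\neq z$ put
$$\theta(x)=\min_{v}\frac{x_v}{z_v},\qquad p_1(x)=\frac{x-\theta(x)z}{1-\theta(x)},$$
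where $v$ runs over the vertices of $\tau$. We have $0\leq\theta(x)<1$, and $\theta(x)=0$ on $P_1$. The point $p_1(x)$ lies in the smallest closed simplex containing $x$, and its coordinate at some vertex of $\tau$ is zero. Thus $p_1$ is a continuous retraction of $P\setminus\{z\}$ onto $P_1$. By convexity,
$$G(x)\leq\theta(x)G(z)+(1-\theta(x))G(p_1(x))\leq G(p_1(x)).$$
Hence $p_1$ retracts $U$ onto $U\cap P_1$. It remains to compose $p_1$ with the retraction given by the induction assumption for $P_1$.
\end{proof}

\begin{proposition}\label{Prop}
There exist $\delta\in\Delta$ and $c\geq\lambda$ such that $\delta\circ\varphi\leq c\,\delta$ and
$$\delta(\varphi(b))=c\,\delta(b)\quad\text{whenever}\quad b\in S,\ \ \delta(b)>0.$$
\end{proposition}

\begin{proof}
The function $c(\delta)=\|\delta\circ\varphi\|$ is continuous on $\Delta$. On the set where it is positive we have a continuous map to $\Delta$,
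$$\Phi(\delta)=\rho\big(c(\delta)^{-1}\,\delta\circ\varphi\big).$$
By lemma \ref{L5}, the set $U=\{\delta\in\Delta\mid G(\delta)>0\}$ is a nonempty upper set. If $\delta\in U$, then $c(\delta)\geq G(\delta\circ\varphi)=\lambda G(\delta)>0$. Moreover, by lemma \ref{L1}(1),
\begin{equation}\label{growth}
G(\Phi(\delta))\geq\frac{\lambda}{c(\delta)}\,G(\delta).
\end{equation}
In particular, $\Phi$ maps $U$ to itself.

Fix a metric on $\Delta$ and a number $\varepsilon>0$. Subdivide $\Delta$ into simplices of diameter less than $\varepsilon$, and let $p:U\to Q$ be given by lemma \ref{L6} for this subdivision. By lemma \ref{L4} and the Lefschetz theorem, the map $p\circ\Phi:Q\to Q$ has a fixed point $\delta_\varepsilon$. The distance between $\delta_\varepsilon$ and $\Phi(\delta_\varepsilon)$ is less than $\varepsilon$. By \eqref{growth},
$$G(\delta_\varepsilon)=G\big(p(\Phi(\delta_\varepsilon))\big)\geq G(\Phi(\delta_\varepsilon))\geq\frac{\lambda}{c(\delta_\varepsilon)}\,G(\delta_\varepsilon).$$
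Since $G(\delta_\varepsilon)>0$, we get $c(\delta_\varepsilon)\geq\lambda$.

Let $\delta\in\Delta$ be a limit point of the points $\delta_\varepsilon$ as $\varepsilon\to 0$. It may lie outside $U$, but $c=c(\delta)\geq\lambda$. Hence $\Phi$ is continuous at $\delta$, and
$$\delta=\Phi(\delta)=\rho(c^{-1}\delta\circ\varphi).$$
Both assertions now follow from lemma \ref{L1}.
\end{proof}

\begin{proof}[Proof of theorem \emph{\ref{Th3}}]
Let $\delta$ and $c$ be as in proposition \ref{Prop}. Since $\|\delta\|=1$, there is a generator $a$ with $\delta(a)=1$. The elements $a,\varphi(a),\ldots,\varphi^{n-1}(a)$ lie in $S$. By induction on $j$,
\begin{equation}\label{first}
\delta(\varphi^j(a))=c^j,\qquad 0\leq j\leq n.
\end{equation}

Consider the associated graded algebra
$$\gr A=\bigoplus_{s\in\R}\ \{b\in A\mid\delta(b)\leq s\}\big/\{b\in A\mid\delta(b)<s\}.$$
It is a domain. For $b\neq 0$ let $\bar b$ be the class of $b$ in the component of degree $\delta(b)$. Any $n+1$ nonzero elements $b_0,\ldots,b_n\in A$ satisfy a nonzero polynomial relation over $\F$. Give the $i$-th variable the weight $\delta(b_i)$. The terms of the highest weight form a nonzero relation between $\bar b_0,\ldots,\bar b_n$. Since $\gr A$ is generated by homogeneous elements, its transcendence degree is at most $n$.

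The inequality $\delta\circ\varphi\leq c\,\delta$ shows that $\varphi$ induces an endomorphism $\psi$ of the algebra $\gr A$, which maps the component of degree $s$ to the component of degree $cs$. By construction,
\begin{equation}\label{criterion}
\psi^m(\bar b)\neq 0\quad\text{if and only if}\quad\delta(\varphi^m(b))=c^m\delta(b).
\end{equation}
By \eqref{first}, we have $\psi^n(\bar a)\neq 0$. Now \eqref{kernels} implies that $\psi^m(\bar a)\neq 0$ for all $m$. Thus
$$\delta(\varphi^m(a))=c^m\quad\text{for all } m\geq 0.$$
By \eqref{upper}, we get $c^m\leq\deg\varphi^m$, so $c\leq\lambda$. Therefore $c=\lambda$, and (a), (b) are proved. Property (c) is lemma \ref{L2}.
\end{proof}

\begin{proof}[Proof of theorem \emph{\ref{Th1}}]
(a) There is nothing to prove if $\lambda=\lambda(\varphi)=1$. Otherwise, in view of \textbf{\ref{reductions}}, we can apply theorem \ref{Th3}. All powers of $\lambda$ lie in the group $\Z w_1+\cdots+\Z w_r$. Hence the additive group of $\Z[\lambda]$ is finitely generated, of rank at most $n$. This means that $\lambda$ is an algebraic integer of degree at most $n$.

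Let $\lambda'$ be a conjugate of $\lambda$. Extend the embedding $\Q(\lambda)\to\mathbb C$, $\lambda\mapsto\lambda'$, to a $\Q$-linear map $\iota:\R\to\mathbb C$. By properties (b) and (c),
$$|\lambda'|^m=\big|\iota\big(\delta(\varphi^m(a))\big)\big|\leq C\Big(\sum_{i=1}^r|\iota(w_i)|\Big)\deg\varphi^m.$$
Taking $m$-th roots we get $|\lambda'|\leq\lambda$.

(b) Let $\lambda$ be a weak Perron number of degree $r\leq n$. By \cite{Lind}, it is the spectral radius of a nonnegative integer matrix. This matrix has a nonnegative eigenvector with eigenvalue $\lambda$ and with sum of coordinates $1$. These conditions are linear equations and inequalities over the ordered field $\Q(\lambda)$, so the coordinates can be chosen in $\Q(\lambda)$.

Let $u_1,\ldots,u_k$ be the positive coordinates and let $\Sigma\subset\R$ be the additive monoid that they generate. Then $\lambda\Sigma\subseteq\Sigma$, and hence $\Sigma$ spans $\Q(\lambda)$ over $\Q$. A finitely generated submonoid of a lattice without nonzero invertible elements embeds in a free commutative monoid. Therefore the monoid algebra $A=\bigoplus_{\sigma\in\Sigma}\F T^\sigma$ is a subalgebra of a polynomial algebra, and $\dim A=r$. We have
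$$\sigma/\max_i u_i\leq\ell(T^\sigma)\leq\sigma/\min_i u_i.$$
So the endomorphism $T^\sigma\mapsto T^{\lambda\sigma}$ has dynamical degree $\lambda$. It remains to adjoin $n-r$ variables on which it acts identically.
\end{proof}

\section{Automorphisms and PI-algebras}

\begin{proof}[Proof of theorem \emph{\ref{Th2}}]
We may assume that $\F$ is algebraically closed. Suppose that $\lambda=\lambda(\varphi)$ has degree $n\geq 2$; in particular, $\lambda>1$. Keep the notation from the proof of theorem \ref{Th3}.

The elements $\psi(\bar a),\ldots,\psi^n(\bar a)$ have degrees $\lambda,\ldots,\lambda^n$, which are linearly independent over $\Q$. Hence these elements are algebraically independent. So the image of $\psi$ has transcendence degree $n$, and $\ker\psi=(0)$. By \eqref{criterion},
\begin{equation}\label{exact}
\delta(\varphi(b))=\lambda\,\delta(b)\quad\text{for all } b\in K^*.
\end{equation}

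By properties (b) and (c), the group $\Lambda=\delta(K^*)$ is free abelian of rank $n$. Choose $z_1,\ldots,z_n\in K$ whose degrees form a basis of $\Lambda$. They are algebraically independent, so $K$ is a finite extension of $K_0=\F(z_1,\ldots,z_n)$. Both valued fields have value group $\Lambda$ and residue field $\F$.

The stability theorem \cite[Theorem 1.1]{Kuhlmann} implies that a valuation of $\F(z_1,\ldots,z_n)$, trivial on $\F$ and with rationally independent values of the $z_i$, is defectless. Hence $K$ lies in the henselization of $K_0$. In particular, $K$ is separable over $K_0$ and embeds in the completion of $K_0$. This completion consists of the series $\sum_{\alpha\in\Z^n}c_\alpha z^\alpha$, $c_\alpha\in\F$, that have only finitely many terms of degree above any given bound. The derivations $\partial_j=z_j\,\partial/\partial z_j$ act on such series termwise. By separability, they preserve $K$ and form a $K$-basis of $\operatorname{Der}_\F(K)$. Thus
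$$h=\det\big(\partial_j(x_i)\big)\in K^*.$$

We claim that $\delta(h)=0$. The usual Jacobian of the automorphism $\varphi$ is a constant $\gamma\in\F^*$. Compute $\det(\partial_j(\varphi(x_i)))$ by the chain rule, first through $x_1,\ldots,x_n$ and then through $\varphi(z_1),\ldots,\varphi(z_n)$. We get
\begin{equation}\label{chain}
\gamma h=\varphi(h)\det\left(\frac{\partial_j(\varphi(z_i))}{\varphi(z_i)}\right).
\end{equation}
Let $z_1^{m_{i1}}\cdots z_n^{m_{in}}$ be the monomial of the highest degree in $\varphi(z_i)$. By \eqref{exact}, $(m_{ij})$ is the matrix of multiplication by $\lambda$ on $\Lambda$. Since $\varphi(K)=K$, we have $\lambda\Lambda=\Lambda$, and so $\det(m_{ij})=\pm1$. The $(i,j)$-entry of the matrix in \eqref{chain} equals $m_{ij}$ plus terms of negative degree. Hence its determinant has degree $0$. Now \eqref{exact} and \eqref{chain} give $\delta(h)=\lambda\delta(h)$, which proves the claim.

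Distinct monomials $z^\alpha$ have distinct degrees. Therefore the claim implies that the series $h$ has a nonzero constant term.

On the other hand, expand $x_1,\ldots,x_n$ in series. By multilinearity, $h$ is a convergent sum of scalar multiples of the expressions
$$\det(\alpha_1,\ldots,\alpha_n)\,z^{\alpha_1+\cdots+\alpha_n},\qquad\alpha_i\in\Z^n.$$
The determinant vanishes if $\alpha_1+\cdots+\alpha_n=0$. So the constant term of $h$ is zero, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \emph{\ref{Th4}}]
We may assume that $\F$ is algebraically closed. Let $X_1,\ldots,X_q$ be the generic matrices and let $P$ be the polynomial algebra in their entries. The algebra $R$ is graded and generated in degree $1$. Hence the length of an element of $R$ is the highest degree of its entries.

An endomorphism $\varphi$ of $R$ defines an endomorphism $\widetilde\varphi$ of $P$ that sends the entries of $X_i$ to the entries of $\varphi(X_i)$. It commutes with simultaneous conjugation of the matrices. Hence it preserves the algebra of invariants $A=P^{GL_s}$, which is graded, finitely generated and of dimension $(q-1)s^2+1$. The length of an element of $A$ and its polynomial degree differ at most by a constant factor. It follows that $\lambda(\widetilde\varphi|_A)\leq\lambda(\varphi)$.

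Let $\sigma_1,\ldots,\sigma_s$ denote the coefficients of the characteristic polynomial of a matrix, where $\sigma_j$ has degree $j$. The algebra $R$ is a domain \cite{Amitsur}. So, if $\varphi^m(X_i)\neq 0$, then its highest homogeneous component is not nilpotent. Hence for some $j$ the polynomial
$$\widetilde\varphi^{\,m}(\sigma_j(X_i))=\sigma_j(\varphi^m(X_i))$$
has degree $j\,\ell(\varphi^m(X_i))$. Since $\sigma_j(X_i)\in A$, we get $\lambda(\widetilde\varphi|_A)=\lambda(\varphi)$. It remains to apply theorem \ref{Th1}(a) to $A$.
\end{proof}

Two examples show the limits of these results.

(i) The bound in theorem \ref{Th2} is attained. Consider the automorphism
$$x_i\mapsto x_{i+1}\quad(1\leq i<n),\qquad x_n\mapsto x_1+(x_2\cdots x_n)^2.$$
The degrees $e_m$ of the polynomials $\varphi^m(x_1)$ satisfy $e_{m+n}=2(e_{m+1}+\cdots+e_{m+n-1})$. Hence $\lambda(\varphi)$ is a root of $T^{n-1}-2(T^{n-2}+\cdots+1)$, which is irreducible by Eisenstein's criterion. If we send $x_n$ to $(x_1\cdots x_n)^2$ instead, then we get an endomorphism whose dynamical degree has degree $n$.

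(ii) Theorem \ref{Th1}(a) does not hold for all affine domains. Let $A$ be the algebra of Laurent polynomials in three variables, and let $\varphi$ be the monomial automorphism given by the companion matrix of $T^3+T-1$. Then $\lambda(\varphi)$ is the absolute value of the nonreal roots of this polynomial. Its minimal polynomial is $T^6-T^4-1$, of degree $6>\dim A$. We do not know whether the dynamical degree of an endomorphism of an arbitrary affine commutative algebra is an algebraic integer.

\end{document}
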